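\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Capl}{\operatorname{Cap}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Structure of finitely generated Jordan algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated Jordan algebra over a field of characteristic different from two is, modulo a nilpotent ideal, a subdirect product of a special algebra and Albert algebras. In particular, the radical of a free Jordan algebra of finite rank is nilpotent.
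\end{abstract}

\maketitle

\section{Introduction}

The division of Jordan algebras into special and exceptional ones is as old as the subject, \cite{JNW}, \cite{Al}. Let $k$ be a field of characteristic $\neq 2$. A commutative $k$-algebra $J$ is a Jordan algebra if
$$(a^2\cdot b)\cdot a=a^2\cdot(b\cdot a),\qquad a,b\in J.$$
An associative algebra $E$ with the product $a\cdot b=\frac12(ab+ba)$ is a Jordan algebra $E^+$, and subalgebras of such algebras are called special. A finite-dimensional simple Jordan algebra which is not special has dimension $27$ over its center and is called an Albert algebra. Orders in Albert algebras are called Albert rings.

Let $J_n$ be the free unital Jordan algebra on $x_1,\dots,x_n$. A Jordan polynomial is an s-identity if it lies in the kernel of $J_n\to k\langle x_1,\dots,x_n\rangle^+$, and is essential otherwise. Non-zero s-identities exist for $n\geq 3$, \cite{AP}, \cite{Gl}. A Jordan algebra is PI if it satisfies an essential identity. We denote by $\Sp(J)$ the smallest ideal of $J$ with special quotient. It contains all values of s-identities, and can be larger than the ideal they generate, \cite{Co}.

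Zelmanov proved that a prime non-degenerate Jordan algebra is special or an Albert ring, \cite{Z1}, \cite{Z2}. This describes an arbitrary Jordan algebra modulo its McCrimmon radical, which is locally nilpotent but need not be nilpotent, even for a finitely generated algebra. Medvedev showed that the radical of $J_n$ is non-zero for $n\geq 32$, \cite{M1}. One is thus led to ask whether the radical of $J_n$ is nilpotent. For free alternative algebras the same question was answered positively by Shestakov in finite rank, \cite{Sh}, and by Zelmanov and Shestakov in characteristic zero and any rank, \cite{ZS}.

For finitely generated Jordan PI-algebras, nilpotency of the nil radical was proved by Shestakov in the special case, \cite{Sh}, and by Medvedev in general, \cite{M2}. This does not apply to $J_n$, which is not PI for $n\geq2$. Without the PI condition, Medvedev proved that each absolute zero divisor of a finitely generated algebra generates a nilpotent ideal, \cite{M3}. His papers \cite{M4}, \cite{M5} also concern free algebras; we have not been able to consult their texts. To our knowledge the question has remained open. See \cite{DH} for recent work on $J_n$.

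We will answer it in a stronger form, which applies to all finitely generated algebras. Let $N(J)$ be the set of elements of $J$ which are killed by every homomorphism into a special algebra and by every homomorphism onto a finite-dimensional Albert algebra. Our main result, Theorem~\ref{main}, is that
$$\text{\emph{the ideal $N(J)$ is nilpotent for every finitely generated Jordan algebra $J$.}}$$
For $J=J_n$ this ideal is the Jacobson radical. We also show that for $n\geq 3$ the algebra $J_n$ has an ideal which is an Albert ring. It is generated by a central element which annihilates all identities of the Albert algebra in $n$ variables, Theorem~\ref{albert}. As far as we recall, central elements and Albert subrings are considered in \cite{M5}, so we claim no priority for their mere existence.

The method follows Kashuba and Serganova, \cite{KS}, who study Jordan bimodules by passing to the Tits--Kantor--Koecher (TKK) algebra $\g$ and its universal central extension $\hat\g$. There unital bimodules become modules with three degrees, and special modules become modules with two degrees. We apply this to the adjoint module. An inner ideal gives a quotient of $\g$ with two degrees, on which s-identities must act by zero. Since $\g$ has only three degrees, this forces every s-identity to be annihilated by an essential polynomial. The defining relation of $\hat\g$ then lets us find one polynomial which annihilates all of $\Sp(J)$, and this reduces the problem to PI-algebras. The use of the inner ideals $U_{\lambda-a}J$, and the principle that s-identities evaluated on an inner ideal absorb multiplications into it, come from Zelmanov's proof of his theorem, see \cite{Z2} and \cite[Part III]{Mc}.

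Section 2 contains the computations in $\g$, and Section 3 collects facts on special algebras, multiplication operators and PI-algebras. In Section 4 we find annihilators of s-identities. The main theorem is proved in Section 5, and Albert ideals are constructed in Section 6.

Algebras are assumed unital, with the exception of ideals and inner ideals. Adjoining a unit does not change $N(J)$, so the main theorem holds without this assumption. Juxtaposition always denotes an associative product. An associative algebra is called affine if it is finitely generated over $k$.

\section{TKK construction, annihilators and inner ideals}

Let $L_a$ be the operator of multiplication by $a\in J$. We put
$$a\circ b=2a\cdot b,\qquad U_a=2L_a^2-L_{a^2},\qquad \{a,b,c\}=(U_{a+c}-U_a-U_c)b.$$
In a special algebra $U_ab=aba$ and $\{a,b,c\}=abc+cba$. In any Jordan algebra
\begin{gather}
\{a,1,c\}=a\circ c,\qquad \{a,b,c\}+\{a,c,b\}=a\circ(b\circ c),\label{switch}\\
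L_{(a\cdot c)\cdot b}+L_aL_bL_c+L_cL_bL_a=L_{a\cdot b}L_c+L_{b\cdot c}L_a+L_{c\cdot a}L_b.\label{jordan}
\end{gather}
The operators $D_{a,b}=[L_a,L_b]$ are derivations, and
\begin{equation}\label{cyclic}
D_{a\cdot b,c}=D_{a,b\cdot c}+D_{b,a\cdot c}.
\end{equation}
By Macdonald's theorem, an identity in three variables which is linear in one of them and holds in special algebras holds in all Jordan algebras. For all this see \cite{J}, \cite{Mc}.

The TKK algebra of $J$ is a graded Lie algebra $\g=\g[-1]\oplus\g[0]\oplus\g[1]$. Here $\g[\pm1]=J^\pm$ are two copies of $J$, the space $\g[0]=[J^+,J^-]$ acts faithfully on $J^+\oplus J^-$, and
$$[[a^\pm,b^\mp],c^\pm]=\{a,b,c\}^\pm .$$
For an ideal $I$ of $J$ set $I^\perp=\{p\in J\mid \{p,J,I\}=0\}$. This is Zelmanov's annihilator, and the next lemma is standard.

\begin{lem}\label{ann}
The space $I^\perp$ is an ideal of $J$, and $I^\perp\cdot I=0$.
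\end{lem}
\begin{proof}
Let $p\in I^\perp$, $s\in I$, $z\in J$. From \eqref{switch} we get in turn $p\circ I=0$, $\{p,s,z\}=0$ and $\{z,p,s\}=0$. Hence $[p^+,s^-]=0$, and $p^+$ centralizes
$$\mathfrak i=I^-+[I^+,J^-]+[J^+,I^-]+I^+.$$
Conversely, if $p^+$ centralizes $\mathfrak i$, then $p\in I^\perp$. The space $\mathfrak i$ is stable under $\g[0]$, and so is its centralizer. Applying $[z^+,1^-]$ to $p^+$ we obtain $z\circ p\in I^\perp$.
\end{proof}

Fix $v\in J$ and let $B=U_vJ$. The formula $U_{U_vx}=U_vU_xU_v$ shows that $U_bJ\subset B$ for all $b\in B$. In particular $B$ is closed under multiplication. The quotient of $\g$ by the sum of $J^-$, $B^+$ and the stabilizer of $B^+$ in $\g[0]$ has only two degrees. The following proof writes down the corresponding special representation of $B$.

\begin{lem}\label{absorb}
If $f$ is an s-identity and $b_1,\dots,b_r\in B$, then $\{J,J,f(b_1,\dots,b_r)\}\subset B$.
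\end{lem}
\begin{proof}
Fix $q,z\in J$ and put $Dy=\{q,z,y\}$. Macdonald's theorem gives
$$b^2\circ y=b\circ(b\circ y)-2U_by,\qquad D(b^2)=b\circ Db-U_b(z\circ q).$$
For $b\in B$ define an operator on $(J/B)\oplus k$ by
$$\sigma(b)(y+B,\,t)=(b\circ y+tDb+B,\ 0).$$
The two identities say that $\sigma(b^2)=\sigma(b)^2$. So $\sigma$ is a homomorphism of $B$ into a special algebra, and it kills $f(b_1,\dots,b_r)$. Evaluating at $(0,1)$ we get $Df(b_1,\dots,b_r)\in B$.
\end{proof}

Let $J[\lambda]=J\otimes k[\lambda]$. The next lemma allows one to substitute $a$ for $\lambda$, as in the proof of the Cayley--Hamilton theorem.

\begin{lem}\label{CH}
Let $a\in J$ and $\sum_i w_i\lambda^i\in U_{\lambda-a}J[\lambda]$. Then $\sum_i[(a^i)^-,w_i^+]=0$ in $\g$.
\end{lem}
\begin{proof}
By linearity it is enough to consider
$$\lambda^jU_{\lambda-a}u=\lambda^{j+2}u-\lambda^{j+1}a\circ u+\lambda^jU_au,\qquad u\in J.$$
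Since $\g[0]$ acts faithfully, we have to check that for all $y\in J$
\begin{align*}
\{u,a^{j+2},y\}-\{a\circ u,a^{j+1},y\}+\{U_au,a^j,y\}&=0,\\
\{a^{j+2},u,y\}-\{a^{j+1},a\circ u,y\}+\{a^j,U_au,y\}&=0.
\end{align*}
In a special algebra both follow from $ua^{j+2}-(au+ua)a^{j+1}+(aua)a^j=0$ and its mirror image. Now apply Macdonald's theorem.
\end{proof}

\section{Auxiliary facts}

\subsection{Special algebras}
Let $*$ be the involution of $k\langle X\rangle$ which fixes $X$, and let $SJ(X)\subset k\langle X\rangle^+$ be the Jordan subalgebra generated by $X$. We use three classical results.
\begin{itemize}
\item (Cohn) The Jordan algebra of symmetric elements of $k\langle X\rangle$ is generated by $X$ and the tetrads $abcd+dcba$ with $a,b,c,d\in X$, \cite{Co}.
\item (Shirshov--Cohn) The algebra $J_2$ maps isomorphically onto the algebra of symmetric elements of $k\langle x_1,x_2\rangle$, \cite[Ch.~I]{J}.
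\item (Zelmanov) For infinite $X$ the algebra $SJ(X)$ has a non-zero ideal $I$ such that $abcd+dcba\in I$ for all $a,b,c,d\in I$, \cite{Z2}, \cite{MZ}.
\end{itemize}
We need the following known consequence, cf.\ \cite{MZ}.

\begin{lem}\label{eater}
For every $\ell$ there are an essential polynomial $t(y)=t(y_1,\dots,y_r)$ and a Jordan polynomial $\Theta(y;z_1,\dots,z_\ell)$, linear in each $z_i$, such that in the free associative algebra
$$\Theta(y;z_1,\dots,z_\ell)=t(y)z_1\cdots z_\ell+z_\ell\cdots z_1t(y).$$
\end{lem}
\begin{proof}
Let $I_0=I$ be Zelmanov's ideal and let $I_{j+1}$ be spanned by all $aba$ with $a,b\in I_j$. These are non-zero ideals of $SJ(X)$, because $z\circ U_ab=\{z\circ a,b,a\}-U_a(z\circ b)$. Let $E_j$ be the span of non-empty associative products of elements of $I_j$. The identity
$$abaz=a\{b,a,z\}-(aza)b$$
shows that $E_{j+1}z\subset E_j$ for $z\in SJ(X)$. Take $0\neq t\in I_\ell$ and variables $z_1,\dots,z_\ell$ which do not occur in $t$. Then $u=tz_1\cdots z_\ell\in E_0$, and $u+u^*\in I$ by Cohn's theorem. It remains to lift $t$ and $u+u^*$ to Jordan polynomials, and to take the component of the second lift which is linear in each $z_i$.
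\end{proof}

\subsection{Multiplication operators}
Let $\U(J)$ be the universal multiplicative envelope for unital $J$-bimodules. We denote its generators again by $L_a$; they satisfy \eqref{jordan}. If $J$ is generated by $x_1,\dots,x_n$, then $\U(J)$ is generated by the $L_{x_i}$ and $L_{x_i\cdot x_j}$, so it is affine. For an ideal $I$ of $J$ let $\U_I$ be the ideal of $\U(J)$ generated by $L_I$. Then $\U(J/I)=\U(J)/\U_I$. If $J$ is finite-dimensional and $I$ is its radical, then $\U_I$ is nilpotent, \cite[Ch.~VI]{J}.

\begin{lem}\label{mult}
\begin{enumerate}
\item If a subspace $V\subset J$ is stable under all derivations, then $J\cdot(J\cdot V)$ is an ideal.
\item If $J$ is generated by $n$ elements, then the image $\M$ of $\U(J)$ in $\End J$ is spanned by products of $4n+2$ operators $L_a$.
\item If $J$ is finitely generated, then every finite-dimensional unital bimodule is a bimodule over a finite-dimensional quotient of $J$.
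\end{enumerate}
\end{lem}
\begin{proof}
(1) The spaces $V\subset J\cdot V$ are stable under all $D_{a,b}$. Hence for $v\in V$ the element $L_aL_bL_cv$ is symmetric in $a,b,c$ modulo $J\cdot(J\cdot V)$. By \eqref{jordan} it is also skew-symmetric in $a,c$, so it lies in $J\cdot(J\cdot V)$.

(2) Filter $\M$ by the number of factors $L_a$ and pass to the associated graded algebra. There $L_aL_bL_c=-L_cL_bL_a$, the elements $D_{a,b}$ of degree two are central, and
$$2L_aL_bL_c=D_{a,b}L_c+D_{a,c}L_b+D_{b,c}L_a.$$
So the component of degree $4n+3$ is spanned by products $D_1\cdots D_{2n+1}L_a$. By \eqref{cyclic} we may assume that each $D_j$ has the form $D_{x_i,z}$ with $x_i$ a generator. Some $x_i$ is used three times. In every word of the expansion $L_{x_i}$ therefore occupies two positions of the same parity, and such a word is zero. Products of fewer than $4n+2$ factors can be lengthened by $L_1=1$.

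(3) Let $L_a$ now denote the action on the bimodule, and let $Q$ consist of all $b$ with $L_b=0$ and $L_{b\cdot x_i}=0$ for every generator $x_i$. It has finite codimension. For $b\in Q$ the set $\{a\mid L_{a\cdot b}=0\}$ is a subalgebra by \eqref{jordan}, hence equals $J$. Now \eqref{jordan} with $a\in Q$ gives $L_{(a\cdot c)\cdot b}=0$ for all $b,c$. Thus $Q$ is an ideal.
\end{proof}

\subsection{PI-algebras}
The link with the associative theory is the following theorem of Medvedev.

\begin{thm}[\cite{M2}]\label{medvedev}
If $J$ is a finitely generated Jordan PI-algebra, then $\U(J)$ is an associative PI-algebra.
\end{thm}

Let $E$ be an affine associative PI-algebra. We write $\Capl_m$ for the Capelli polynomial with $m$ alternating variables and $\Capl_m(E)$ for the ideal generated by its values. We use the following facts, see \cite{Ro}, \cite{BR}.
\begin{itemize}
\item[(P1)] Simple $E$-modules have finite and bounded dimension over $k$. The Jacobson radical of $E$ is nilpotent (Razmyslov--Kemer--Braun).
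\item[(P2)] The algebra $E\otimes E^{op}$ is PI (Regev).
\item[(P3)] There is a multilinear polynomial $g_d$ which is central and non-zero on $M_d(k)$ (Razmyslov). It vanishes on smaller matrices. If $k$ is infinite, $E$ satisfies the identities of $M_d(k)$ and some value of $g_d$ is invertible, then $E$ is a finite module over its center (Artin--Procesi).
\item[(P4)] If $E$ is finite over its center, then the center is affine (Artin--Tate). Hence $E$ is finitely presented.
\item[(P5)] If $\Capl_{m+1}(E)=0$, then there is a homomorphism $\theta$ from $E$ to an algebra finite over an affine central subalgebra such that $(\ker\theta)\Capl_m(E)^2=0$. This is the Razmyslov--Zubrilin theorem on the obstruction to integrality, combined with Shirshov's height theorem, \cite{BR}.
\end{itemize}
Only (P1) is needed for the main theorem.

\section{Annihilators of s-identities}

In this section $J$ is an arbitrary Jordan algebra. We write $x,y$ for the generators of $J_2$.

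\begin{lem}\label{phi}
For every $m_0$ there are $m\geq m_0$ and a linear combination $\Phi$ of operators $U_q$, $q\in J_2$, such that $\Phi(x^i)=0$ for $0\leq i<m$ and $\Phi(x^m)\neq0$.
\end{lem}
\begin{proof}
Identify $J_2$ with the symmetric elements of $k\langle x,y\rangle$. Its component $H_e$ of degree $e$ satisfies $2^{e-1}\leq\dim H_e\leq 2^e$. Put $D=2^{m_0+7}$ and
$$W=\bigoplus_{0\leq e<D/2}H_e\otimes H_{D-e},\qquad \dim W\geq \tfrac D2\, 2^{D-2}=2^{D+4+m_0}.$$
For $w=\sum p_j\otimes q_j\in W$ the operator $\Phi_w(z)=\sum\{U_yp_j,z,U_yq_j\}$ is a linear combination of operators $U_q$. Since $\Phi_w(x^i)\in H_{D+4+i}$, the conditions $\Phi_w(x^i)=0$ for $i<m_0$ amount to fewer than $2^{D+4+m_0}$ linear equations. Let $w\neq0$ be a solution.

The tensor $\sum(p_j\otimes q_j+q_j\otimes p_j)$ is non-zero, because its two halves lie in different bidegrees. If $i>D$ and $u,v$ are words of total length $D$, then the word $yuy\,x^i\,yvy$ determines $u$ and $v$. Hence $\Phi_w(x^i)\neq0$ for $i>D$. Take $\Phi=\Phi_w$ and the least $m$ with $\Phi(x^m)\neq 0$.
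\end{proof}

\begin{prop}\label{key}
For every $d$ there is a non-zero $p\in J_2$ such that for any s-identity $f$ of degree at most $d$ all Jordan algebras satisfy
$$\{p(a,b),\,z,\,f(u_1,\dots,u_r)\}=0.$$
\end{prop}
\begin{proof}
Take $m\geq 2d$ and $\Phi$ from Lemma~\ref{phi} and put $p=\Phi(x^m)$. We may assume that $f$ is homogeneous of degree $e\leq d$. Let $a,z,q,u_1,\dots,u_r\in J$ and $B=U_{\lambda-a}J[\lambda]$. Consider
$$w=\lambda^{m-2e}f(U_{\lambda-a}u_1,\dots,U_{\lambda-a}u_r)=\sum_{i=0}^m w_i\lambda^i,\qquad w_m=f(u_1,\dots,u_r).$$
Then $w\in B$, and $\{q,z,w\}\in B$ by Lemma~\ref{absorb} applied to $J[\lambda]$. Put $Y_i=(a^i)^-$. Lemma~\ref{CH} gives
$$\sum_i[Y_i,w_i^+]=0,\qquad \sum_i[Y_i,\{q,z,w_i\}^+]=0.$$
Let $X_i=[w_i^+,z^-]$ and $\delta=\ad q^+$, so that $\delta X_i=-\{q,z,w_i\}^+$. Since $\g$ has no components of degree $\pm2$, we have $[Y_i,z^-]=0$ and $\delta^2X_i=0$. Therefore
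$$\sum_i[Y_i,X_i]=\sum_i[Y_i,\delta X_i]=\sum_i[Y_i,\delta^2X_i]=0.$$
The Leibniz rule gives $[\delta^2Y,X]=\delta^2[Y,X]-2\delta[Y,\delta X]+[Y,\delta^2X]$, whence $\sum_i[\delta^2Y_i,X_i]=0$. As $\delta^2Y_i=-2(U_qa^i)^+$, this means that
$$\sum_{i=0}^m\{U_qa^i,z,w_i\}=0\qquad\text{for all } q,z\in J.$$
The $w_i$ do not depend on $q$. So we may replace $U_q$ by the operator $\Phi$ evaluated at $x=a$, $y=b$. Only the term with $i=m$ survives, and it is the required expression.
\end{proof}

Let $I_d(J)$ be the ideal generated by the values of all s-identities of degree at most $d$.

\begin{cor}\label{bounded}
For every $d$ the algebra $J/I_d(J)^\perp$ is PI.
\end{cor}
\begin{proof}
Let $V_d$ be the span of these values. Partial linearizations of s-identities are s-identities, so $V_d$ is stable under derivations. By Lemma~\ref{mult}(1), $I_d(J)\subset V_{d+2}$. Take $p$ from Proposition~\ref{key} for the degree $d+2$. All its values lie in $I_d(J)^\perp$, and $p$ is essential by the Shirshov--Cohn theorem.
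\end{proof}

\section{Finitely generated algebras}

Throughout this section $J$ is generated by $x_1,\dots,x_n$.

\subsection{A graded version of the associative envelope}
Let $\R=\bigoplus_{\ell\geq 0}\R_\ell$ be the quotient of the tensor algebra of the space $J$ by the following quadratic relations, in which $\gen a\in\R_1$ is the image of $a\in J$ and $h=\gen 1$:
\begin{align}
\gen a\gen b+\gen b\gen a&=h\gen{a\circ b},\label{r1}\\
[\gen{a\circ b},\gen c]&=[\gen a,\gen{b\circ c}]+[\gen b,\gen{a\circ c}].\label{r2}
\end{align}
Taking $b=1$ in \eqref{r1} we see that $h$ is central. If $J\subset E^+$ and the brackets $\gen{\ }$ are omitted, both relations hold in $E$. Relation \eqref{r2} is the one which defines the universal central extension $\hat\g$, see \cite{AG}. The proof below is modelled on the homogenization method for PBW deformations, cf.\ \cite{CS}.

\begin{lem}\label{rees}
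Multiplication by $h$ is injective on $\R_\ell$ for $\ell\geq 4n+4$.
\end{lem}
\begin{proof}
In $\R/h\R$ the generators anticommute, and \eqref{r2} becomes
$$\gen{a\circ b}\gen c=\gen a\gen{b\circ c}+\gen b\gen{a\circ c}.$$
By induction on the degree of the first factor, any product of two generators is a sum of products $\gen{x_i}\gen z$. A product of $\ell_0=2n+2$ generators is then a sum of terms with a repeated factor $\gen{x_i}$, and vanishes. Thus
\begin{equation}\label{onto}
\R_\ell=h\R_{\ell-1}\qquad\text{for }\ell\geq\ell_0.
\end{equation}

Let $K_\ell$ be the kernel of $h$ on $\R_\ell$ and let $Q\subset J\otimes J$ be the space of relations. For all $\ell\geq1$ we have exact sequences
$$\R_{\ell-1}\otimes Q\to\R_\ell\otimes J\to\R_{\ell+1}\to0,$$
compatible with left multiplication by $h$. Let $\ell\geq\ell_0$ and $u\in K_{\ell+1}$. Lift $u$ to $\tilde u\in\R_\ell\otimes J$. Then $h\tilde u$ comes from $\R_\ell\otimes Q$, which equals $h\R_{\ell-1}\otimes Q$ by \eqref{onto}. So we can change the lift to achieve $h\tilde u=0$, that is, $\tilde u\in K_\ell\otimes J$. Hence $K_{\ell+1}=K_\ell\R_1$. For $\ell\geq2\ell_0$ we obtain
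$$K_\ell=K_{\ell_0}\R_{\ell-\ell_0}=K_{\ell_0}h\R_{\ell-\ell_0-1}=0.\qedhere$$
\end{proof}

\begin{prop}\label{specializer}
The algebra $J/\Sp(J)^\perp$ is PI.
\end{prop}
\begin{proof}
Put $\ell=4n+4$, and let $s\in\Sp(J)$, $z\in J$. By \eqref{r1} the map $a\mapsto h^{-1}\gen a$ is a homomorphism $J\to\R[h^{-1}]^+$. So $\gen s$ is killed by a power of $h$, and Lemma~\ref{rees} gives $\gen z\gen sh^{\ell-2}=0$. In other words,
\begin{equation}\label{tensor}
z\otimes s\otimes1\otimes\dots\otimes1\in\sum_{i=0}^{\ell-2}J^{\otimes i}\otimes Q\otimes J^{\otimes(\ell-2-i)}.
\end{equation}

Take $t$ and $\Theta$ from Lemma~\ref{eater}. If one of the relations \eqref{r1}, \eqref{r2}, with $a,b,c$ new variables, is inserted into two adjacent arguments $z_i,z_{i+1}$ of $\Theta$, the result is an s-identity. The polynomial $\Theta(y;z_1,z_2,1,\dots,1)-\{t(y),z_1,z_2\}$ is an s-identity too. Let $d$ bound the degrees of these finitely many s-identities, and put $I=I_d(J)\subset\Sp(J)$. For any values of $y$ in $J$, the map $J^{\otimes\ell}\to J/I$ induced by $\Theta$ kills the right hand side of \eqref{tensor}. Therefore
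$$\{t(y),z,s\}\in I.$$

Let $T_1=I^\perp$ and let $T_2$ be the preimage in $J$ of the ideal $(\Sp(J)/I)^\perp$ of $J/I$. We have just shown that $T_2$ contains all values of $t$. By Corollary~\ref{bounded}, $T_1$ contains all values of an essential polynomial $p$. By Macdonald's theorem
$$\{u^3,z,s\}=u\circ\{u^2,z,s\}-U_u\{u,z,s\}.$$
If $u\in T_1\cap T_2$, both triple products on the right lie in $I$, and $u\cdot I=u^2\cdot I=0$. Hence $u^3\in\Sp(J)^\perp$. So $J/\Sp(J)^\perp$ satisfies the identity $(U_pt)^3=0$. It is essential, since the free associative algebra has no zero divisors.
\end{proof}

\subsection{The nilpotent ideal}

\begin{thm}\label{main}
Let $J$ be a finitely generated Jordan algebra over a field of characteristic $\neq2$. Then $N(J)$ is nilpotent. Thus, modulo a nilpotent ideal, $J$ is a subdirect product of a special algebra and a family of finite-dimensional Albert algebras.
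\end{thm}
\begin{proof}
Put $N=N(J)$ and $T=\Sp(J)^\perp$. Since $N\subset\Sp(J)$, we have $T\cdot N=0$. By Proposition~\ref{specializer} and Theorem~\ref{medvedev}, $E=\U(J/T)$ is an affine PI-algebra.

Let $M$ be a simple $E$-module. It is finite-dimensional by (P1), so by Lemma~\ref{mult}(3) it is a bimodule over a finite-dimensional quotient $\bar J$ of $J$. Every simple quotient of $\bar J$ is special or an Albert algebra. Hence the image $\bar N$ of $N$ lies in the radical of $\bar J$. The ideal $\U_{\bar N}$ of $\U(\bar J)$ is then nilpotent, and it annihilates $M$.

It follows that $L_N$ lies in the Jacobson radical of $E$. By (P1) there is $m$ such that
$$L_{a_1}\cdots L_{a_m}J\subset T\qquad\text{for all } a_1,\dots,a_m\in N.$$
A product of at least $2^m$ elements of $N$, with any bracketing, has the form $L_{a_1}\cdots L_{a_m}a$ with $a_i\in N$, as one sees by passing $m$ times to the longer factor. So it lies in $T$. A product of at least $2^{m+1}$ elements of $N$ then lies in $T\cdot N=0$.
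\end{proof}

\begin{cor}\label{free}
For every $n$ the Jacobson radical of $J_n$ equals $N(J_n)$ and is nilpotent.
\end{cor}
\begin{proof}
If $z$ is in the radical, then $1-z$ is invertible. So the image of $z$ in $k\langle x_1,\dots,x_n\rangle$ is a scalar. The same holds for all scalar multiples of $z$, none of which can map to $1$, so this image is zero. Hence $z$ is an s-identity. It also vanishes in every simple quotient, so $z\in N(J_n)$. Conversely, a nilpotent ideal lies in the radical.
\end{proof}

\begin{cor}
If a finitely generated Jordan algebra $J$ has no Albert quotients, then $\Sp(J)$ is nilpotent. This applies to finitely generated nil algebras and to finitely generated homomorphic images of special algebras.
\end{cor}
\begin{proof}
Here $\Sp(J)=N(J)$. An Albert algebra is not nil, and by \cite{AP} it is not a homomorphic image of a special algebra.
\end{proof}

\section{Albert ideals of free algebras}

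Let $\A$ be the split Albert algebra over $k$. Sending $x_1,\dots,x_n$ to generic elements gives a homomorphism $J_n\to\A\otimes k[\xi]$, where $k[\xi]$ is the polynomial ring in $27n$ variables. Its kernel $A_n$ is the ideal of identities of the Albert algebra. We first show that a block decomposition of finite-dimensional modules produces central elements, and then apply this to Jordan bimodules.

\subsection{Central elements in associative algebras}
In this subsection $k$ is algebraically closed. We use Krull's theorem in the following form: if $V$ is a finite module over an affine commutative algebra, then the submodules $\mathfrak aV$, with $\mathfrak a$ an ideal of finite codimension, have zero intersection.

\begin{lem}\label{survive}
Let $H\neq0$ be a finite-dimensional ideal of an affine algebra $E$. Suppose that $\gamma\in E$ is central modulo $H$, that $\gamma H=H$, and that $(E/H)[\gamma^{-1}]$ is finite over its center. Then $H$ has non-zero image in some finite-dimensional quotient of $E$.
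\end{lem}
\begin{proof}
By (P4) the center of $(E/H)[\gamma^{-1}]$ is generated by $\gamma^{\pm1}$ and the images of some $z_1,\dots,z_r\in E$. Since $E$ is affine, after multiplying by a power of $\gamma$ we may assume that the $z_i$ are central modulo $H$. Choose a non-constant polynomial $\phi$ with $\phi(z_i)H=H\phi(z_i)=0$ for all $i$. Then the elements $\phi(z_i)^2$ are central in $E$.

Let $t$ act on $E$ as left multiplication by $\gamma$, and consider the right $E$-module $V=k[t^{\pm1}]\otimes_{k[t]}E$. There is an exact sequence
$$0\to H\to V\to(E/H)[\gamma^{-1}]\to0.$$
So $V$ is finite over the commutative algebra generated by the operators $t^{\pm1}$ and $\phi(z_i)^2$, which commute with the action of $E$. By Krull's theorem $\mathfrak aV\cap H=0$ for some ideal $\mathfrak a$ of finite codimension in this algebra. Then $V/\mathfrak aV$ is a finite-dimensional $E$-module, and $H$ does not annihilate the image of $1\otimes1$.
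\end{proof}

\begin{prop}\label{central}
Let $E$ be an affine PI-algebra and let $\gamma\in E$ be a power of a value of $g_d$. Suppose that every finite-dimensional quotient of $E$ has the form $E_1\times E_2$, where $E_1$ satisfies the identities of $M_d(k)$ and $\gamma$ is nilpotent in $E_2$. Then some power $\gamma^q$, $q\geq 1$, is central, and $E[\gamma^{-q}]$ is finite over its center.
\end{prop}
\begin{proof}
The hypothesis passes to quotients of $E$ and to powers of $\gamma$. Note that $\gamma$ is central in $E_1$.

Assume first that $\gamma$ is central. Let $E'=E[\gamma^{-1}]$ and let $I\subset E'$ be the ideal of values of the identities of $M_d(k)$. A finite-dimensional quotient of $E'$ is a quotient of $E$ in which $\gamma$ is invertible, so $I$ vanishes there. By (P3) and (P4) the algebra $E'/I$ is finite over its center and finitely presented. Hence $I$ is a finitely generated ideal. If $I\neq0$, it has a simple quotient bimodule $H=I/I'$, which is finite-dimensional by (P1) and (P2). Lemma~\ref{survive}, applied to $E'/I'$ and the element $1$, gives a contradiction. So $E'$ is finite over its center.

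It remains to show that in general a power of $\gamma$ is central. In a simple quotient of $E$ the element $\gamma$ is scalar or nilpotent. By (P1) some power of $\gamma$ is central modulo the Jacobson radical, which is nilpotent. By induction along the powers of the radical we may therefore assume that $K^2=0$, where $K$ is the ideal generated by the commutators of $\gamma$ with the generators of $E$.

Then $K$ is a finitely generated module over the affine PI-algebra $\Lambda=(E/K)\otimes(E/K)^{op}$, in which $l=\gamma\otimes1$ and $r=1\otimes\gamma$ are central. Suppose that $l$ is not nilpotent on $K$. Then $K[l^{-1}]\neq0$ has a simple quotient $H$ over $\Lambda[l^{-1}]$. It is finite-dimensional, so $l^{-1}$ acts on it as a polynomial in $l$, and $H=K/K'$ for some ideal $K'$. By the first part of the proof $(E/K)[\gamma^{-1}]$ is finite over its center. Lemma~\ref{survive} shows that $H$ survives in a finite-dimensional quotient $E_1\times E_2$ of $E/K'$. But $H$ vanishes in $E_1$, where $\gamma$ is central, and in $E_2$, because $\gamma H=H$.

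Thus $l$ is nilpotent on $K$, and by symmetry so is $r$. If $l^jK=r^jK=0$, then for every $x\in E$
$$[\gamma^{2j},x]=\sum_{i=0}^{2j-1}l^ir^{2j-1-i}[\gamma,x]=0.\qedhere$$
\end{proof}

\subsection{Construction of the ideal}
The algebra $\A$ is generated by three elements and is not a homomorphic image of a special algebra, \cite{AP}. Fix an epimorphism $J_3\to\A$. Since $\A$ is simple, some s-identity $s\in J_3$ is mapped to $1$. Since $\A$ is central simple, $\U(J_3)$ maps onto $\End\A=M_{27}(k)$. So we can choose $W_1,\dots,W_r\in\U(J_3)$ such that
$$\gamma=g_{27}(L_sW_1,W_2,\dots,W_r)\in\U(J_3)$$
acts on $\A$ as the identity. Through $J_3\subset J_n$ the element $\gamma$ acts on all $J_n$-bimodules, $n\geq3$.

\begin{lem}\label{blocks}
Let $k$ be algebraically closed and $n\geq 3$.
\begin{enumerate}
\item Let $J_n\to B$ be a homomorphism to a finite-dimensional Jordan algebra. Then $B=(\A\otimes Z)\times B'$, where $Z$ is commutative and associative and $\gamma$ acts nilpotently on $B'$. Either factor may be zero.
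\item Every finite-dimensional quotient of $\U(J_n)$ has the form $E_1\times E_2$, where $E_1$ satisfies the identities of $M_{27}(k)$ and $\gamma$ is nilpotent in $E_2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By the Albert--Penico--Taft theorem, \cite[Ch.~VII]{J}, the radical of $B$ has a semisimple complement. Let $e$ be the unit of a summand of this complement isomorphic to $\A$. The Peirce space $B_{1/2}(e)$ carries a unital special representation of $\A$, so it is zero and $e$ is central. By Jacobson's factorization theorem, \cite{J2}, a Jordan algebra which contains $\A$ with the same unit is the tensor product of $\A$ and its center. Splitting off all such $e$ we get $B=(\A\otimes Z)\times B'$, where $B'$ is special modulo its radical. The image of $s$ in $B'$ lies in the radical, so $\gamma$ is nilpotent on $B'$.

(2) Let $M$ be a faithful finite-dimensional module over the quotient. By Lemma~\ref{mult}(3) it is a bimodule over a finite-dimensional quotient $\bar J$ of $J_n$. Apply (1) to the split null extension $B=\bar J\oplus M$. The ideal $M$ is the sum of its intersections with the two factors. On $\A\otimes Z$ the algebra $\U(J_n)$ acts through $M_{27}(Z)$, and $\gamma$ acts as an element of $Z$. Hence $M=M_1\oplus M_2$ as a module, where $\gamma$ is invertible on $M_1\subset\A\otimes Z$ and nilpotent on $M_2$. The two projections are polynomials in $\gamma$, and the assertion follows.
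\end{proof}

\begin{thm}\label{albert}
Let $k$ be any field of characteristic $\neq2$. There is $c\in J_3\setminus A_3$ with the following properties.
\begin{enumerate}
\item All values of $c$ in all Jordan algebras are central.
\item For every $n\geq3$ there is $m$ such that $c^m\cdot A_n=0$. The ideal $c^m\cdot J_n$ of $J_n$ is an Albert ring.
\end{enumerate}
\end{thm}
\begin{proof}
We will take $c=\gamma^e(1)$ for a suitable $e$. This element is mapped to $1\in\A$, so it is not in $A_3$. Assertion (1) and the equality $c^m\cdot A_n=0$ can be checked over the algebraic closure. So until the last paragraph we assume that $k$ is algebraically closed.

Let $I=I_d(J_n)$ with $d=\deg s$, and let $T=I^\perp$. By Corollary~\ref{bounded} and Theorem~\ref{medvedev}, $E=\U(J_n)/\U_T$ is an affine PI-algebra. By Lemma~\ref{blocks}(2) and Proposition~\ref{central}, some $\gamma^q$ is central in $E$, and $E[\gamma^{-q}]$ is finite over its center. Thus $\gamma^q\in\U_I$ and $[\gamma^q,L_y]\in\U_T$ for all $y\in J_n$. Since $I\cdot T=0$, both $\U_I\U_T$ and $\U_T\U_I$ annihilate $J_n$. Therefore $\gamma^{2q}$ commutes with all $L_y$ on $J_n$.

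Let $e$ be the exponent $2q$ obtained for $n=5$. Then $\gamma^e(x_4\cdot x_5)=x_4\cdot\gamma^e(x_5)$. Setting $x_5=1$ gives $\gamma^e(x_4)=c\cdot x_4$. Hence $c\cdot(x_4\cdot x_5)=x_4\cdot(c\cdot x_5)$ is an identity of Jordan algebras. This proves (1), and shows that $\gamma^e=L_c$ on every $J_n$.

Next we show that every element of $A_n$ is killed by a power of $c$. We may assume that $e$ divides $q$. As $c\in I$, we have $c\cdot T=0$, so $J_n[c^{-1}]$ is a cyclic $E[\gamma^{-q}]$-module. It is therefore finite over an affine commutative algebra of operators which commute with all multiplications. By Krull's theorem its ideals of finite codimension have zero intersection. On each finite-dimensional quotient $\gamma$ is invertible, so by Lemma~\ref{blocks}(1) this quotient has the form $\A\otimes Z$. Hence $A_n$ vanishes in $J_n[c^{-1}]$.

We now bound the power. Let $\M$ be the image of $\U(J_n)$ in $\End J_n$ and let $\mathcal C=\Capl_{730}(\M)$; note that $27^2=729$. Substitute for each argument of $\Capl_{730}$ a product of $4n+2$ multiplications by new variables, and apply the resulting operator to one more new variable. This is a single identity of $\A$. By the previous paragraph, used in a larger rank, it is killed by a power of $c$. By Lemma~\ref{mult}(2) the same power of $L_c$ annihilates $\mathcal C$.

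Let $\bar\M=\M/\mathcal C$ and take $\theta$ from (P5). The simple quotients of $\bar\M/\Capl_{729}(\bar\M)$ are matrix algebras of size less than $27$, and $\gamma$ vanishes in them. By (P1) a power of $L_c=\gamma^e$ lies in $\Capl_{729}(\bar\M)^2$, and so annihilates $\ker\theta$. The target of $\theta$ is Noetherian, so the annihilators of the powers of $\theta(L_c)$ stabilize. Altogether, there is $m$ such that every element of $\M$ killed by a power of $L_c$ is killed by $L_c^m$. Applying this to $L_a$ with $a\in A_n$, we get $c^m\cdot A_n=0$.

Finally, let $k$ be arbitrary. The algebra $J_n/A_n$ spans $\A\otimes k(\xi)$ over $k(\xi)$. So it is prime, non-degenerate and not special, and by \cite{Z2} it is an Albert ring. The image of $c$ is a non-zero element of $k[\xi]$. If $c^m\cdot z\in A_n$, then $z\in A_n$, and so $c^m\cdot z=0$. Thus $c^m\cdot J_n$ is isomorphic to the ideal $c^m\cdot(J_n/A_n)$, which has the same central closure as $J_n/A_n$.
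\end{proof}

\end{document}
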